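\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The optimal boundary H\"older exponent for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{fractional $p$-Laplacian, boundary regularity, Schauder estimates, indicial roots}

\begin{abstract}
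For solutions $u$ of fractional $p$-Laplace equations, we determine the optimal H\"older exponent of $u/d^s$ at the boundary points where this quotient does not vanish. The result covers all $s\in(0,1)$ and $p\in(1,\infty)$, and the exponent is read off from the zeros of an explicit meromorphic function. It shows that the linear boundary Schauder theory does not extend to $p\ne2$. For $1<p<2$ the exponent lies strictly between $s$ and $\min\{2s,1\}$, so $u/d^s$ need not be Lipschitz even for a flat boundary and zero right-hand side. For large $p$ it comes from non-real zeros and is asymptotic to $\pi^4s/(3\log^3p)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the behavior near $\partial\Omega$ of solutions to
\begin{equation}\label{eq.main}
\left\{\begin{alignedat}{2}
(-\Delta_p)^su&=f&&\qquad\text{in }\Omega\cap B_2,\\
u&=0&&\qquad\text{in }B_2\setminus\Omega.
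\end{alignedat}\right.
\end{equation}
Here $\Omega\subset\R^n$ is open, $s\in(0,1)$, $p\in(1,\infty)$ and
\[
(-\Delta_p)^su(x)\coloneqq\mathrm{p.v.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy.
\]
Solutions typically vanish like $d^s$, where $d(x)\coloneqq\dist(x,\R^n\setminus\Omega)$. The quantity that carries their finer boundary regularity is therefore $u/d^s$.

For $p=2$ this quotient is well understood. Ros-Oton and Serra \cite{RS14} proved that it is H\"older continuous up to the boundary. Grubb \cite{Gru15} proved that it is smooth up to the boundary when $\Omega$ and $f$ are smooth. At finite regularity there is a Schauder theory \cite{RS16,AR20}, in which $u/d^s$ gains $s$ derivatives over $f$.

Much less is known for $p\ne2$. In $C^{1,1}$ domains, Iannizzotto, Mosconi and Squassina obtained the bound $|u|\le cd^s$ in \cite{IMS16}. The H\"older continuity of $u/d^s$, with some small exponent, is proved in \cite{IMS20} for $p\ge2$ and in \cite{IM24} for $p<2$. It was recently extended to unbounded right-hand sides \cite{IM26}, and the boundary trace of $u/d^s$ appears in the Pohozaev identity of \cite{Ort26}. For rougher boundaries, Byun, Kim and Song \cite{BKS25} proved sharp integrability estimates for $u/d^s$ in Reifenberg flat domains. Nystr\"om \cite{Nys26} proved a boundary Harnack inequality in such domains for $2\le p<2/(1-s)$, and Biswas and Quaas \cite{BQ26} studied cones and Lipschitz domains.

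Our starting point is \cite{BKS25}, where solutions are compared with solutions in a half-space. A method of this kind can give at most the regularity available in the half-space, and the input used there is the boundedness of $u/d^s$. This raises a basic question: how regular is $u/d^s$ when the boundary and the data are as good as one likes? We answer it in the H\"older scale at all boundary points where $u/d^s\neq0$. By Hopf's lemma, these are all the boundary points for positive solutions of the usual Dirichlet problems.

\subsection{Assumptions and main results}
We first describe the domains and the data.

\begin{definition}\label{def.dom}
Let $\gamma\in(0,1)$, $L\ge1$ and $\hat d(x)\coloneqq d(x)-\dist(x,\Omega)$. We call $\Omega$ \emph{$(\gamma,L)$-regular} if for each $z\in\partial\Omega\cap B_2$ there is a unit vector $\nu_z$ with
\begin{equation}\label{eq.dom}
|\hat d(x)-(x-z)\cdot\nu_z|\le L|x-z|^{1+\gamma}\qquad\text{for all }x\in\R^n.
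\end{equation}
\end{definition}

Half-spaces and bounded $C^{1,\gamma}$ domains have this property. We assume that $f$ is bounded, and that for each $z\in\partial\Omega\cap B_2$ there is a number $f_z$ with
\begin{equation}\label{eq.f}
|f(x)-f_z|\le L|x-z|^{(\gamma-s)_+}\qquad\text{for }x\in\Omega\cap B_2.
\end{equation}
For $\gamma\le s$ this asks only for boundedness. Solutions to \eqref{eq.main} are weak solutions in $W^{s,p}(B_2)\cap L^{p-1}_{sp}(\R^n)$; see Section \ref{sec.pre}.

The exponent is defined through the function
\begin{equation}\label{eq.Phi}
\Phi(\zeta)\coloneqq\int_0^1\kappa(t)\,t^{s-1}(1-t^{-\zeta})(1-t^{1+\zeta})\,dt,\qquad
\kappa(t)\coloneqq\frac{(1-t^s)^{p-2}}{(1-t)^{1+sp}}.
\end{equation}
The integral converges for $-1-s<\re\zeta<s$, and $\Phi$ continues meromorphically to $-1-s<\re\zeta<1+s$. It has finitely many zeros with $0<\re\zeta<1$ (Lemma \ref{lem.Phi}). We set
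\[
\bar\gamma\coloneqq\begin{cases}1&\text{if $p$ is an even integer},\\ \min\{1,sp\}&\text{otherwise},\end{cases}
\]
and
\begin{equation}\label{eq.gs}
\gamma_*=\gamma_*(s,p)\coloneqq\min\Big(\{\bar\gamma\}\cup\{\re\zeta:\ \Phi(\zeta)=0,\ 0<\re\zeta<1\}\Big)\in(0,1].
\end{equation}
Our first result gives regularity below $\gamma_*$.

\begin{theorem}\label{thm.reg}
Let $n\ge1$ and $0<\gamma<\gamma_*$. Let $\Omega$ be $(\gamma,L)$-regular, let $f$ satisfy \eqref{eq.f}, and let $u$ be a weak solution to \eqref{eq.main}. Assume that $u/d^s$ has a finite nonzero limit at a point $z_0\in\partial\Omega\cap B_1$. Then there are $r,c>0$ such that $u/d^s$ has a limit $a(z)$ at every $z\in\partial\Omega\cap B_r(z_0)$, and
\begin{equation}\label{eq.reg}
\left|\frac{u(x)}{d^s(x)}-a(z)\right|\le c|x-z|^\gamma\qquad\text{for all }x\in\Omega\cap B_r(z_0).
\end{equation}
\end{theorem}

A quantitative version is given in Proposition \ref{prop.eps}. For positive solutions of the Dirichlet problem, the assumption at $z_0$ always holds.

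\begin{corollary}\label{cor}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded $C^{1,1}$ domain and let $0<\gamma<\gamma_*$. Let $u\in W^{s,p}(\R^n)$ vanish outside $\Omega$ and solve $(-\Delta_p)^su=f$ in $\Omega$. Assume that $f\ge0$ is bounded and nontrivial, and that $f\in C^{\gamma-s}(\overline\Omega)$ if $\gamma>s$. Then \eqref{eq.reg} holds for all $x\in\Omega$ and $z\in\partial\Omega$. The same is true for the first Dirichlet eigenfunction if $\gamma<\min\{\gamma_*,sp\}$.
\end{corollary}

The second result shows that $\gamma_*$ cannot be improved, even for the best possible domain and data.

\begin{theorem}\label{thm.sharp}
Let $n\ge1$ and $\gamma_*<\gamma<1$. There is a weak solution $u\ge0$ to \eqref{eq.main} with $\Omega=\{x_n>0\}$ and $f=0$ such that $u/d^s$ has a positive limit $a$ at the origin and
\[
\limsup_{\Omega\ni x\to0}|x|^{-\gamma}\left|\frac{u(x)}{d^s(x)}-a\right|=\infty.
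\]
\end{theorem}

The third result describes $\gamma_*$.

\begin{theorem}\label{thm.val}
Let $s\in(0,1)$.
\begin{itemize}
\item[(i)] If $p=2$, then $\gamma_*=1$.
\item[(ii)] If $1<p<2$, then $\Phi$ has exactly one zero $\gamma_1$ with $0<\re\gamma_1<\min\{2s,1\}$. It is real, and
\[
s<\gamma_*=\min\{\gamma_1,sp\}<\min\{2s,1\}.
\]
\item[(iii)] As $p\to2$ with $p\ne2$, we have $\gamma_*\to\min\{2s,1\}$.
\item[(iv)] As $p\to\infty$,
\[
\gamma_*=(1+o(1))\,\frac{\pi^4}{3}\,\frac{s}{\log^3p},
\]
and for large $p$ the minimum in \eqref{eq.gs} is attained only at non-real zeros.
\end{itemize}
\end{theorem}

\begin{remark}\,
\begin{itemize}
\item[(i)] The analogue of Grubb's theorem thus fails for every $p\in(1,2)$ and every $s$. For $s<1/2$ the exponent is discontinuous at $p=2$. For large $p$, even the $C^s$ regularity of $u/d^s$ fails. The obstruction is then the oscillating mode $d^{s+\re\zeta}\cos(\im\zeta\,\log d)$.
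\item[(ii)] We are not aware of an earlier determination of this exponent for any $p\ne2$.
\item[(iii)] Estimate \eqref{eq.reg} is a statement at boundary points. We do not study interior moduli of continuity, points where $a(z)=0$, the endpoint $\gamma=\gamma_*$, or expansions of order $\gamma\ge1$. The examples in Theorem \ref{thm.sharp} are solutions of the localized problem \eqref{eq.main}.
\end{itemize}
\end{remark}

\subsection{Techniques}
Near a point where $u/d^s\ne0$, the solution is close to a multiple of $U=(x_n)_+^s$, and we linearize around $U$. The linearized operator $\cL$ satisfies $\cL x_n^{s+\zeta}=c_0\Phi(\zeta)x_n^{\zeta-s}$. The zeros of $\Phi$ thus play the role of indicial roots, as in the theory of conical points \cite{Kon67}. The overall scheme is a blow-up argument with a Liouville theorem, as in \cite{Ser15,RS16}. Linearizing around a flat profile is in the spirit of \cite{Sav07,DeS11}. Two difficulties have to be overcome.

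First, $\cL$ has interior order $2-p(1-s)$, which may be negative, and its kernel is degenerate or singular along the level sets of $U$. So we have no uniform H\"older estimate to provide compactness. We work with weak limits instead. Using only the monotonicity of the operator, we show that the weak limit solves the linearized equation, and that weak convergence to zero is automatically locally uniform. No gradient estimate for $u$ is needed, and this is why all $s$ and $p$ can be treated together.

Second, for $\gamma\ge s$ the blow-up limits grow too fast for $\cL$ to be defined. In the linear theory one then works modulo polynomials in $x$ \cite{DSV19,AR20}. Here the divergent part of the tail is a polynomial in $u(x)$, and its monomials correspond exactly to the poles of $\Phi$. The Taylor expansion that produces this polynomial is limited by the smoothness of $|t|^{p-2}t$. This is the source of the bound $\gamma_*\le sp$.

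\section{Preliminaries}\label{sec.pre}
\subsection{Notation}
The letter $c$ denotes positive constants that may change from line to line. We write
\[
J(t)\coloneqq|t|^{p-2}t,\quad K(z)\coloneqq|z|^{-n-sp},\quad H\coloneqq\{x_n>0\},\quad U(x)\coloneqq(x_n)_+^s,\quad\delta g\coloneqq g(x)-g(y).
\]
Inside integrals, $K$ stands for $K(x-y)$. The space $L^{p-1}_{sp}(\R^n)$ consists of those $u$ with $\int|u|^{p-1}(1+|y|)^{-n-sp}\,dy<\infty$. A function $u\in W^{s,p}_{\rm loc}(D)\cap L^{p-1}_{sp}(\R^n)$ is a weak solution to $(-\Delta_p)^su=f$ in an open set $D$ if
\[
\frac12\iint J(\delta u)\,\delta\varphi\,K\,dx\,dy=\int f\varphi\,dx
\]
for every $\varphi\in W^{s,p}(\R^n)$ with compact support in $D$.

We use three known facts. Weak solutions with bounded $f$ are continuous in $D$ \cite{Coz17}. The function $U$ solves $(-\Delta_p)^sU=0$ in $H$, both weakly and pointwise \cite[Section 3]{IMS16}. For $n=1$ and $g\in W^{s,p}((-1,2))\cap L^{p-1}_{sp}(\R)$, there is a weak solution to $(-\Delta_p)^su=0$ in $(0,1)$ in the same class with $u=g$ outside $(0,1)$, and the comparison principle holds \cite[Proposition 2.12]{BLS18}, \cite[Proposition 2.10]{IMS16}.

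\subsection{The linearized operator}
For $\ep\ge0$ we set
\[
J_\ep(a,b)\coloneqq(p-1)\,b\int_0^1|a+t\ep b|^{p-2}\,dt.
\]
For $\ep>0$ this equals $\ep^{-1}(J(a+\ep b)-J(a))$. It is nondecreasing in $b$, it is odd in $(a,b)$, and
\begin{equation}\label{eq.Je}
|J_\ep(a,b)|\le c(|a|^{p-2}+1)|b|\qquad\text{if }\ep|b|\le1.
\end{equation}
The linearized operator is
\[
\cL v(x)\coloneqq\mathrm{p.v.}\int_{\R^n}k(x,y)\,\delta v\,dy,\qquad k(x,y)\coloneqq(p-1)|\delta U|^{p-2}K(x-y),\qquad x\in H.
\]
It commutes with translations in $x'=(x_1,\dots,x_{n-1})$, and $\cL[v(\lambda\,\cdot)]=\lambda^{2s}(\cL v)(\lambda\,\cdot)$. Integrating first in $y'$, we see that for every $D\Subset H$,
\begin{equation}\label{eq.ktail}
\sup_{x\in D}\int_{|y|>R}(|\delta U|^{p-2}+1)K\,dy\to0\qquad\text{as }R\to\infty.
\end{equation}

We put $\kappa_i\coloneqq(-1)^i\binom{p-2}{i}$, so that $\kappa(t)=\sum_{is<1}\kappa_it^{is}+O(t)$ as $t\to0$.

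\begin{lemma}\label{lem.Phi}\,
\begin{itemize}
\item[(i)] $\Phi$ is meromorphic in $-1-s<\re\zeta<1+s$. Its poles are simple, and they are the points $(i+1)s$ with $\kappa_i\ne0$.
\item[(ii)] The only zero of $\Phi$ with $-1<\re\zeta\le0$ is $\zeta=0$, and it is simple.
\item[(iii)] We have $\re\Phi(\zeta)\ge c^{-1}$ whenever $|\re\zeta|\le1$ and $|\im\zeta|\ge c$. The constant is locally uniform in $p$.
\item[(iv)] For $|\re\zeta|<s$ we have $\cL(x_n)_+^{s+\zeta}=c_0\Phi(\zeta)x_n^{\zeta-s}$ in $H$, where $c_0=c_0(n,s,p)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
The integrand in \eqref{eq.Phi} is $\kappa(t)t^{s-1}(1+t-t^{-\zeta}-t^{1+\zeta})$, and it is $O((1-t)^{p(1-s)-1})$ near $t=1$. Inserting the expansion of $\kappa$ on $(0,1/2)$ gives (i).

For $\zeta=\xi+i\eta$ we have
\begin{equation}\label{eq.re}
\re\big[1+t-t^{-\zeta}-t^{1+\zeta}\big]=(1-t^{-\xi})(1-t^{1+\xi})+(t^{-\xi}+t^{1+\xi})(1-\cos(\eta\log t)).
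\end{equation}
If $-1<\xi\le0$ and $\zeta\neq0$, this is positive almost everywhere. Also $\Phi'(0)=\int_0^1\kappa\,t^{s-1}(1-t)\log t\,dt<0$. This proves (ii).

For (iii), split the integral at $1-\tau$. By \eqref{eq.re}, the part over $(1-\tau,1)$ has real part at least $-c\tau^{p(1-s)}$. By the Riemann--Lebesgue lemma, the continuation of the remaining part tends to $\int_0^{1-\tau}\kappa\,t^{s-1}(1+t)\,dt$ as $|\eta|\to\infty$, uniformly in $\xi$ and locally uniformly in $p$. It suffices to take $\tau$ small.

For (iv), we may take $x=e_n$ by homogeneity. We integrate in $y'$ and substitute $y_n=1/t$ on $\{y_n>1\}$. With $\beta=s+\zeta$, this gives
\[
\cL(x_n)_+^{\beta}(e_n)=c_0\Big[\frac1{sp}+\int_0^1\kappa(t)\big(1+t^{2s-1}-t^\beta-t^{2s-1-\beta}\big)\,dt\Big].
\]
The bracket vanishes for $\beta=s$, since $\cL U=(p-1)(-\Delta_p)^sU=0$. Subtracting its value at $\beta=s$ gives $\Phi(\zeta)$.
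\end{proof}

\subsection{Tail estimates}\label{sec.tail}
From now on we fix $\gamma\in(0,\bar\gamma)$. We choose $\gamma'\in(\max\{\gamma,s\},\bar\gamma)$ such that $\mu\coloneqq\gamma'/s-1$ is not an integer. We let $m\ge0$ be the largest integer less than $\min\{\mu,p-1\}$. Thus either $m<\mu<\min\{m+1,p-1\}$, or $p$ is even and $m=p-2$. In both cases
\begin{equation}\label{eq.kappa}
\kappa(t)=\sum_{i=0}^m\kappa_it^{is}+O(t^{\gamma'-s})\quad\text{as }t\to0,\qquad\kappa_0,\dots,\kappa_m\ne0.
\end{equation}
The poles of $\Phi$ with $\re\zeta<\gamma'$ are among $s,2s,\dots,(m+1)s$, and each of these points is a pole. Let $\cP_m$ be the space of real polynomials of degree at most $m$, and set
\[
\cD_m\coloneqq\Big\{\varphi\in C_c^\infty(H):\ \int\varphi\,P(U)\,dx=0\text{ for all }P\in\cP_m\Big\}.
\]
For $t>0$ we consider the Taylor remainder
\[
G_t(b)\coloneqq J(t-b)-\sum_{i=0}^m\frac{t^i}{i!}J^{(i)}(-b).
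\]
It satisfies
\begin{equation}\label{eq.G}
\int_{-B}^B|G_t'(b)|\,db\le c\,t^\mu(t+B)^{p-1-\mu}\qquad\text{for }B>0.
\end{equation}
Indeed, if $p$ is even and $m=p-2$, then $G_t$ is constant. Otherwise we may take $t=1$ by homogeneity. Then $G_1'$ is locally integrable because $m<p-1$. For $|b|\ge2$ we have $|G_1'(b)|\le c|b|^{p-3-m}\le c|b|^{p-2-\mu}$, and $p-2-\mu>-1$.

\begin{definition}
Let $\ep\in(0,1]$ and $M\ge1$. We call $u$ \emph{$(\ep,M)$-flat} if $|u|\le MR^s$ in $B_R$ for all $R\ge1$, and
\begin{equation}\label{eq.flat}
(y_n-M\ep R^{1+\gamma})_+^s\le u(y)\le(y_n+M\ep R^{1+\gamma})_+^s\quad\text{in }B_R,\qquad\text{whenever }1\le R\le\ep^{-1/\gamma}.
\end{equation}
\end{definition}

Write $u=U+\ep w$, fix $R$, and let $\ep$ be small. Then \eqref{eq.flat} implies that in $B_R$,
\begin{equation}\label{eq.w}
|w|\le c_R|y_n|^{s-1},\qquad\ep|w|\le c_R\ep^s,\qquad w=0\ \text{ where }y_n<-c_R\ep.
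\end{equation}

\begin{lemma}\label{lem.tail}
Let $D\Subset H$ be a ball, let $M\geq1$, and let $R$ be large. There is a function $\omega$, depending on $D$ and $M$, with $\omega(R)\to0$ as $R\to\infty$, such that the following hold.
\begin{itemize}
\item[(i)] If $u=U+\ep w$ is $(\ep,M)$-flat and $\ep$ is small, then there is $P\in\cP_m$ with
\[
\Big|\int_{|y|>R}J_\ep(\delta U,\delta w)K\,dy-P(u(x))\Big|\le\omega(R)\qquad\text{for }x\in D.
\]
\item[(ii)] If $\varphi\in\cD_m$ is supported in $D$ and $\xi<\gamma'$, then
\[
\int_{H\setminus B_R}|y|^{s+\xi}|\cL\varphi(y)|\,dy\le c(D,\xi)R^{\xi-\gamma'}\|\varphi\|_{L^1}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) For every locally absolutely continuous $G$ and every $\rho\ge1$, we claim that
\begin{equation}\label{eq.BV}
\int_{B_\rho}|G(u)-G(U)|\,dy\le c\,\ep\rho^{n+\gamma}\int_{|b|\le c\rho^s}|G'(b)|\,db.
\end{equation}
If $\ep\rho^\gamma>1$, this follows from $|u|\le M\rho^s$. Otherwise set $h=M\ep\rho^{1+\gamma}$. Both $u(y)$ and $U(y)$ lie in $[(y_n-h)_+^s,(y_n+h)_+^s]$. A given $b>0$ belongs to this interval only if $|y_n-b^{1/s}|\le h$. So \eqref{eq.BV} follows from Fubini's theorem.

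Now put $t=u(x)$, which is comparable to $1$ on $D$. We have
\[
J_\ep(\delta U,\delta w)=J_\ep(\delta U,w(x))+\ep^{-1}\big[J(t-u(y))-J(t-U(y))\big].
\]
The first term is handled by \eqref{eq.Je} and \eqref{eq.ktail}. In the second term we replace $K(x-y)$ by $K(y)$. We apply \eqref{eq.BV} with $G=J(t-\cdot)$ on dyadic annuli, and find that the error is at most $cR^{\gamma-s-1}$. What remains equals
\[
\sum_{i=0}^m\frac{t^i}{i!\,\ep}\int_{|y|>R}\big[J^{(i)}(-u)-J^{(i)}(-U)\big]K(y)\,dy+\frac1\ep\int_{|y|>R}\big[G_t(u)-G_t(U)\big]K(y)\,dy.
\]
The sum is a polynomial in $t$. By \eqref{eq.BV} and \eqref{eq.G}, the last term is at most $cR^{\gamma-s-s\mu}=cR^{\gamma-\gamma'}$.

(ii) For $|y|>R$ we have $\cL\varphi(y)=-\int k(x,y)\varphi(x)\,dx$. The moments of $\varphi$ vanish, so
\[
\cL\varphi(y)=\int\varphi(x)\Big[G'_{U(x)}(U(y))K(y)-J'(\delta U)\big(K(x-y)-K(y)\big)\Big]dx.
\]
For any $G$ we have $\int_{B_\rho\cap H}|G'(U)|\,dy\le c\rho^{n-s}\int_0^{\rho^s}|G'|\,db$. We conclude by summing over dyadic annuli as in (i).
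\end{proof}

\begin{definition}
A \emph{generalized solution} is a function $v$ that vanishes outside $H$, satisfies $|v|\le M(1+|y|)^{s+\gamma}$ for some $M$, and satisfies $\int_Hv\,\cL\varphi\,dy=0$ for all $\varphi\in\cD_m$.
\end{definition}

The integral converges by Lemma \ref{lem.tail}(ii) and Lemma \ref{lem.smooth} below. The class of generalized solutions is invariant under dilations and under translations in $x'$.

\section{Comparison with the linearized equation}
In this section $D\Subset H$ is a ball, $h_0\coloneqq\dist(D,\partial H)/4$, and $D^*$ is the $h_0$-neighborhood of $D$. We fix a nonincreasing $\chi\in C_c^\infty([0,1))$ with $\chi=1$ on $[0,1/2]$, and write $\chi_h\coloneqq\chi(|x-y|/h)$ for $0<h\le h_0$. The radius $R$ is always so large that $D^*\subset B_{R/2}$. For $\varphi$ supported in $D$ and $x\in D$, we define
\[
\langle N^h_\ep w,\varphi\rangle\coloneqq\frac12\iint J_\ep(\delta U,\delta w)\,\delta\varphi\,\chi_hK\,dx\,dy,\qquad
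I^h_\ep w(x)\coloneqq\int_{B_R}J_\ep(\delta U,\delta w)(1-\chi_h)K\,dy.
\]
The sum $\cL^R_\ep w\coloneqq N^h_\ep w+I^h_\ep w$ does not depend on $h$. If $u=U+\ep w$ solves $(-\Delta_p)^su=f$ in a neighborhood of $\overline{D^*}$, then
\begin{equation}\label{eq.LR}
\cL^R_\ep w=\frac f\ep-\int_{|y|>R}J_\ep(\delta U,\delta w)K\,dy\qquad\text{in }D.
\end{equation}
We call $w$ \emph{$\ep$-admissible} if $\ep>0$ and $w\in W^{s,p}(D^*)\cap C(\overline{D^*})$, or if $\ep=0$ and $w\in C^2(\overline{D^*})$.

\begin{lemma}\label{lem.smooth}
For $\psi\in C^2(\overline{D^*})$ there are $\ep_\psi,c_\psi>0$ such that $\|N^h_\ep\psi\|_{L^\infty(D)}\le c_\psi h^{p(1-s)}$ for all $0\le\ep\le\ep_\psi$ and $h\le h_0$.
\end{lemma}
\begin{proof}
Write $\chi_hK=\sum_{l\ge0}K_{2^{-l}h}$, where $K_\rho\coloneqq(\chi_\rho-\chi_{\rho/2})K$ is smooth and even. It suffices to show, for $x\in D$ and $W=U+t\ep\psi$ with $t\in[0,1]$, that
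\[
\Big|\int|\delta W|^{p-2}\,\delta\psi\,K_\rho(x-y)\,dy\Big|\le c\rho^{p(1-s)}.
\]
For small $\ep$ we have $\partial_nW\ge c^{-1}$ in $D^*$. Hence $y\mapsto\eta=(y'-x',W(y)-W(x))$ is a $C^2$ change of variables on $B_{h_0}(x)$, with uniform bounds. It transforms the integral into $\int|\eta_n|^{p-2}g(\eta)\,d\eta$, where $g$ is supported in $\{|\eta|\le c\rho\}$. Since $|\eta_n|^{p-2}$ is locally integrable, only small $\rho$ matter.

We have $y-x=A\eta+O(|\eta|^2)$ for an invertible matrix $A$, and the Jacobian is $|\det A|+O(|\eta|)$. Therefore
\[
g(\eta)=-(\nabla\psi(x)\cdot A\eta)\,K_\rho(A\eta)\,|\det A|+O(\rho^{2-n-sp}).
\]
The first term is odd and contributes nothing. The second contributes at most $c\rho^{p(1-s)}$.
\end{proof}

The next lemma contains the two consequences of monotonicity that we need.

\begin{lemma}\label{lem.mon}
Let $w$ be $\ep$-admissible, with $|w|\le M$ in $D^*$ and $N^h_\ep w\in L^\infty(D)$ for all $h\le h_0$.
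\begin{itemize}
\item[(i)] Let $\psi\in C^2(\overline{D^*})$ and $\ep\le\ep_\psi$. If $\phi\coloneqq(w-\psi)_+$, as a function on $D^*$, has compact support in $D$, then $\int(N^h_\ep w-N^h_\ep\psi)\phi\,dx\ge0$.
\item[(ii)] Let $\varphi\in C_c^\infty(D)$ and $\theta>0$. For all sufficiently small $\ep$ and $h$,
\[
|\langle N^h_\ep w,\varphi\rangle|\le c\,\theta\big(1+\|N^{h_0}_\ep w\|_{L^\infty(D)}\big)+c_\theta h^{p(1-s)}.
\]
The constants and the smallness conditions depend on $w$ only through $M$, and $c$ does not depend on $\theta$.
\end{itemize}
\end{lemma}
\begin{proof}
The integral in (i) equals
\begin{equation}\label{eq.mon}
\frac12\iint\big[J_\ep(\delta U,\delta w)-J_\ep(\delta U,\delta\psi)\big]\,\delta\phi\,\chi_hK\,dx\,dy.
\end{equation}
The integrand is nonnegative, because $\delta\phi$ either vanishes or has the sign of $\delta w-\delta\psi$.

For (ii), take an open set $D'$ with $\supp\varphi\Subset D'\Subset D$. Choose $\psi$ equal to $-2M$ on $D'$ and equal to $2M$ outside a compact subset of $D$. On $D'\times D'$ we have $\delta\psi=0$ and $\delta\phi=\delta w$. So \eqref{eq.mon} with $h=h_0$ and Lemma \ref{lem.smooth} give
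\[
\iint_{D'\times D'}J_\ep(\delta U,\delta w)\,\delta w\,\chi_{h_0}K\,dx\,dy\le c\big(1+\|N_\ep^{h_0}w\|_{L^\infty(D)}\big).
\]
By monotonicity, $J_\ep(a,b)b'\le\theta J_\ep(a,b)b+J_\ep(a,b'/\theta)b'$ for all real $b,b'$. We use this with $b=\delta w$ and $b'=\pm\delta\varphi$, for $h<\dist(\supp\varphi,\partial D')$. The first term is controlled by the last display. The second gives $\langle N^h_\ep(\pm\varphi/\theta),\pm\varphi\rangle$, which is controlled by Lemma \ref{lem.smooth}.
\end{proof}

Let $v$ vanish outside $H$ and satisfy $|v|\le c|y_n|^{s-1}$ in $B_R$. We define the distribution $\cL^Rv$ in $D$ by
\begin{equation}\label{eq.dual}
\langle\cL^Rv,\varphi\rangle\coloneqq\int_{B_R\cap H}v\,\cL\varphi\,dy-\int_Dv(x)\varphi(x)\int_{|y|>R}k(x,y)\,dy\,dx.
\end{equation}
By Lemma \ref{lem.smooth} and the symmetry of $k$, we have $I^h_0v\to\cL^Rv$ in distributions as $h\to0$. If $v$ is $C^2$ in $H$, then $\cL^Rv=\cL_0^Rv$.

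\begin{lemma}\label{lem.lim}
Fix $R$. Let $0\le\ep_j\to0$, and let $w_j$ be $\ep_j$-admissible. Assume that in $B_R$ we have $|w_j|\le c|y_n|^{s-1}$, $\ep_jw_j\to0$ uniformly, and $w_j\rightharpoonup v$ weakly in $L^1$, with $v=0$ outside $H$. Assume also that
\[
\cL^R_{\ep_j}w_j=P_j(U+\ep_jw_j)+e_j\qquad\text{in }D,
\]
where $P_j\in\cP_m$, $\|e_j\|_{L^\infty(D)}\le\omega$ and $e_j\overset{*}{\rightharpoonup}e$. Then:
\begin{itemize}
\item[(i)] $\cL^Rv=P(U)+e$ in $D$ for some $P\in\cP_m$.
\item[(ii)] If $v=0$, then $\limsup_j\|w_j\|_{L^\infty(D')}\le c\,\omega$ for every $D'\Subset D$, where $c=c(n,s,p,D)$.
\end{itemize}
\end{lemma}
\begin{proof}
\textbf{Step 1: The nonsingular part.} Fix $h$ and put $b^h(x)\coloneqq\int_{B_R}k(1-\chi_h)\,dy$. We claim that, uniformly in $D$,
\begin{equation}\label{eq.I}
I^h_{\ep_j}w_j(x)=b^h(x)w_j(x)-\int_{B_R}k(1-\chi_h)v(y)\,dy+o(1).
\end{equation}
Where $|\delta U|\ge\tau>0$, we have $|J_{\ep_j}-J_0|(\delta U,\delta w_j)\le o(1)|\delta w_j|$. The set where $|\delta U|<\tau$ is a thin slab away from $\partial H$, and $w_j$ is bounded on it. By \eqref{eq.Je}, its contribution is small when $\tau$ is small. Hence $I^h_{\ep_j}w_j-I^h_0w_j\to0$ uniformly. Moreover, the map $x\mapsto k(x,\cdot)(1-\chi_h)|y_n|^{s-1}$ is continuous from $\overline D$ to $L^1(B_R)$. Together with the weak convergence, this gives \eqref{eq.I}.

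\textbf{Step 2: The limit equation.} We have
\begin{equation}\label{eq.N}
N^h_{\ep_j}w_j=P_j(U+\ep_jw_j)+e_j-I^h_{\ep_j}w_j.
\end{equation}
In particular, $\|N^{h_0}_{\ep_j}w_j\|_{L^\infty(D)}\le c(1+\|P_j\|)$, where $\|\cdot\|$ is a norm on $\cP_m$. Choose $\varphi_0,\dots,\varphi_m\in C_c^\infty(D)$ dual to $1,U,\dots,U^m$. We test \eqref{eq.N} with these functions and use Lemma \ref{lem.mon}(ii) with a fixed small $h$. This gives
\[
\|P_j\|\le(c\theta+o(1))\|P_j\|+c_{\theta,h}.
\]
Taking $\theta$ small, we see that $P_j$ is bounded. Along a subsequence, $P_j\to P$.

Now let $\varphi\in C_c^\infty(D)$. By \eqref{eq.I}, \eqref{eq.N} and Lemma \ref{lem.mon}(ii),
\[
\Big|\int\big(P(U)+e-I_0^hv\big)\varphi\,dx\Big|\le c\theta+c_\theta h^{p(1-s)}.
\]
Letting $h\to0$ and then $\theta\to0$ proves (i).

\textbf{Step 3: Uniform convergence.} Let $v=0$. Then every limit $P$ of $P_j$ satisfies $|P(U)|=|e|\le\omega$ in $D$. Integrating over $B_R\setminus H$ alone shows that $b^h\ge b_0>0$, with $b_0$ independent of $h$ and $R$.

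Suppose that $\sup_{D'}w_j>\sigma>0$ along a subsequence. Choose a smooth $\psi\geq\sigma$ that equals $\sigma$ on $D'$ and exceeds $\sup_j\|w_j\|_{L^\infty(D^*)}$ outside a compact subset of $D$. Then $\phi_j=(w_j-\psi)_+$ is nonzero, and $w_j>\sigma$ wherever $\phi_j>0$. On that set, \eqref{eq.I} and \eqref{eq.N} give
\[
N^h_{\ep_j}w_j\le2\omega-b_0\sigma+o(1).
\]
Lemmas \ref{lem.mon}(i) and \ref{lem.smooth} now yield $b_0\sigma\le2\omega+c_\psi h^{p(1-s)}$. We let $h\to0$ and obtain $\sigma\le2\omega/b_0$. The lower bound for $w_j$ is proved in the same way, with $(\psi-w_j)_+$ and $\psi\le-\sigma$.
\end{proof}

We can now state the compactness result used in the rest of the paper.

\begin{proposition}\label{prop.cpt}
Let $w_j$ satisfy one of the following two conditions.
\begin{itemize}
\item[(A)] The functions $u_j=U+\ep_jw_j$ are $(\ep_j,M)$-flat with $\ep_j\to0$, and $\limsup_j|w_j(y)|\le M(1+|y|)^{s+\gamma}$ in $H$. There are $Q_j\in\cP_m$ such that, in each ball compactly contained in $H$ and for large $j$,
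\[
(-\Delta_p)^su_j=Q_j(u_j)+o(\ep_j),
\]
where the error is measured in $L^\infty$.
\item[(B)] The $w_j$ are generalized solutions with the same constant $M$, and they are $C^2$ in $H$.
\end{itemize}
Then a subsequence converges weakly in $L^1_{\rm loc}(\R^n)$ to a generalized solution $v$. If $v=0$, then this subsequence converges to $0$ locally uniformly in $H$.
\end{proposition}
\begin{proof}
In case (B) we put $\ep_j=0$. By \eqref{eq.w}, or by the growth bound in case (B), there is a weak limit $v$. It vanishes outside $H$ and satisfies $|v|\le M(1+|y|)^{s+\gamma}$.

We claim that, for each $D$ and each large $R$, the equation in Lemma \ref{lem.lim} holds with $\omega=\omega(R)$, where $\omega(R)\to0$ as $R\to\infty$. In case (A), this follows from \eqref{eq.LR} and Lemma \ref{lem.tail}(i). In case (B), we use \eqref{eq.dual}, \eqref{eq.ktail} and Lemma \ref{lem.tail}(ii) to get
\[
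|\langle\cL^Rw_j,\varphi\rangle|\le\omega(R)\|\varphi\|_{L^1}\qquad\text{for all $\varphi\in\cD_m$ supported in $D$}.
\]
By the Hahn--Banach theorem, $\cL^Rw_j$ is then within $\omega(R)$ of some $P_j(U)$ in $L^\infty(D)$.

Lemma \ref{lem.lim}(i) now gives $|\langle\cL^Rv,\varphi\rangle|\le\omega(R)\|\varphi\|_{L^1}$ for the same test functions. Letting $R\to\infty$ shows that $v$ is a generalized solution. The last assertion follows from Lemma \ref{lem.lim}(ii), again by letting $R\to\infty$.
\end{proof}

\section{Classification of solutions in flat domains}
\begin{theorem}\label{thm.liou}
Let $\gamma\in(0,\bar\gamma)$. Every generalized solution has the form
\begin{equation}\label{eq.liou}
v(x)=\sum_\zeta x_n^{s+\zeta}q_\zeta(\log x_n)\qquad\text{in }H.
\end{equation}
The sum runs over the zeros of $\Phi$ with $0\le\re\zeta\le\gamma$, and $q_\zeta$ is a polynomial of degree less than the multiplicity of $\zeta$. In particular, bounded generalized solutions vanish. If $\gamma<\gamma_*$, then $v$ is a multiple of $U$.
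\end{theorem}
\begin{proof}
For $\theta\in C_c^\infty((0,\infty))$ and a Schwartz function $\eta$ on $\R^{n-1}$, set
\begin{equation}\label{eq.moll}
\tilde v(x)\coloneqq\iint v(\lambda x'-z',\lambda x_n)\,\eta(z')\theta(\lambda)\,dz'\,d\lambda.
\end{equation}
This is again a generalized solution, and it is smooth in $H$. For $n=1$ only Step 2 is needed.

\textbf{Step 1: Bounded solutions.} Let $v$ be bounded. By \eqref{eq.moll}, we may assume that it is smooth in $H$. The function $\cL v$ annihilates $\cD_m$, so $\cL v=P(U)$ for some $P\in\cP_m$. For $\varphi\in C_c^\infty(H)$, the quantity
\[
\int v(\lambda y)\,\cL\varphi\,dy=\lambda^{2s}\int P(\lambda^sU)\varphi\,dx
\]
stays bounded as $\lambda\to\infty$. Hence $P=0$.

Suppose that $S\coloneqq\sup v>0$, and let $\tau>0$. After a translation and a dilation, $v(e_n)>S-\tau$. Fix $\psi\in C_c^\infty(B_{1/2}(e_n))$ with $\psi(e_n)=1$. Then $v+\tau\psi$ attains a global maximum larger than $S$ at some $\bar x\in B_{1/2}(e_n)$. Consequently
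\[
S\int_{\{y_n<0\}}k(\bar x,y)\,dy\le\cL(v+\tau\psi)(\bar x)=\tau\cL\psi(\bar x)\le c\tau.
\]
This is false for small $\tau$. Thus $v\le0$, and likewise $v\ge0$.

\textbf{Step 2: Solutions depending only on $x_n$.} For a function $\phi$ on $\R$, write $\hat\phi(\zeta)=\int e^{\zeta\tau}\phi(\tau)\,d\tau$. Set
\[
Q(\zeta)\coloneqq\prod_{i=0}^m(\zeta-(i+1)s),\qquad A\coloneqq c_0\Phi Q.
\]
By Section \ref{sec.tail}, $A$ is holomorphic in $-1-s<\re\zeta<\gamma'$, and it has the same zeros there as $\Phi$.

Take $\phi\in C_c^\infty(\R)$ and $\varphi'\in C_c^\infty(\R^{n-1})$ with $\int\varphi'=1$, and define
\[
\varphi(x)\coloneqq\varphi'(x')\,x_n^{s-1}\,\big(Q(-\partial_\tau)\phi\big)(\log x_n).
\]
Then $\int x_n^{\zeta-s}\varphi\,dx=Q(\zeta)\hat\phi(\zeta)$, so $\varphi\in\cD_m$. Put
\[
\Lambda(\tau)\coloneqq e^{(1+s)\tau}\int_{\R^{n-1}}\cL\varphi(y',e^\tau)\,dy'.
\]
By Lemma \ref{lem.tail}(ii), $e^{\xi\tau}\Lambda\in L^1(\R)$ for $-1-s<\xi<\gamma'$. By Lemma \ref{lem.Phi}(iv) and the symmetry of $k$, we have $\hat\Lambda=A\hat\phi$ for $|\re\zeta|<s$. By analyticity, this holds in the whole strip $-1-s<\re\zeta<\gamma'$.

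Let $F(\tau)\coloneqq e^{-s\tau}v(e^\tau)$, and let $F_\pm$ be its restrictions to $\{\pm\tau>0\}$, extended by zero. All dilates of $v$ are generalized solutions, so
\[
g(\sigma)\coloneqq\int F_+(\sigma+\tau)\Lambda(\tau)\,d\tau=-\int F_-(\sigma+\tau)\Lambda(\tau)\,d\tau\qquad\text{for all }\sigma\in\R.
\]
Using Lemma \ref{lem.Phi}, choose $\xi_-\in(-1,-s)$ and $\xi_+\in(\gamma,\gamma')$ so that all zeros of $A$ with $\xi_-\le\re\zeta\le\xi_+$ have real part in $[0,\gamma]$. The growth bound on $v$ gives $e^{-\xi_\pm\tau}F_\pm\in L^1$. Hence $e^{-\xi\sigma}g\in L^1$ for both $\xi=\xi_-$ and $\xi=\xi_+$. So $\hat g(-\zeta)$ is bounded and holomorphic between the two lines, and
\[
\hat g(-\zeta)=\pm\hat F_\pm(-\zeta)A(\zeta)\hat\phi(\zeta)\qquad\text{on }\{\re\zeta=\xi_\pm\}.
\]
Fourier inversion on these two lines yields
\[
\int F(\sigma+\tau)(\phi*\phi)(\tau)\,d\tau=\frac1{2\pi i}\Big(\int_{\re\zeta=\xi_+}-\int_{\re\zeta=\xi_-}\Big)e^{\zeta\sigma}\,\frac{\hat g(-\zeta)\hat\phi(\zeta)}{A(\zeta)}\,d\zeta.
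\]
By Lemma \ref{lem.Phi}(iii), the integrand decays rapidly in the strip. The right-hand side is therefore a sum of residues, of the form $\sum e^{\zeta\sigma}q_\zeta(\sigma)$. These sums form a finite-dimensional space. Letting $\phi$ tend to a Dirac mass, we obtain \eqref{eq.liou}.

\textbf{Step 3: Nonzero tangential frequencies.} Suppose that the Fourier transform of $\eta$ has compact support in $\R^{n-1}\setminus\{0\}$. We claim that $\tilde v=0$ in \eqref{eq.moll}. If not, set
\[
S_j\coloneqq\sup_{x\in H}\frac{|\tilde v(x)|}{(j+|x|)^{s+\gamma}}\in(0,\infty),
\]
and choose $x_j=(x_j',d_j)\in H$ at which this quotient exceeds $S_j/2$. The functions
\[
w_j(y)\coloneqq\frac{\tilde v((x_j',0)+d_jy)}{S_j(j+|x_j|)^{s+\gamma}}
\]
satisfy
\[
|w_j(e_n)|\ge\frac12,\qquad|w_j(y)|\le\Big(1+\frac{d_j}{j+|x_j|}|y-e_n|\Big)^{s+\gamma}.
\]
Thus Proposition \ref{prop.cpt}(B) applies. We pass to a subsequence along which $d_j$ is either bounded or tends to infinity.

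In the first case the weak limit is bounded, so it vanishes by Step 1. In the second case, the Fourier transform of $w_j$ in $y'$ is supported in $\{c^{-1}d_j\le|\xi'|\le cd_j\}$. Since the $w_j$ obey a uniform polynomial bound, the weak limit again vanishes. In both cases Proposition \ref{prop.cpt} gives $w_j(e_n)\to0$, a contradiction.

\textbf{Step 4: Conclusion.} By Step 3, for almost every $x_n$ the Fourier transform of $v(\cdot,x_n)$ is supported at the origin. Since $s+\gamma<2$, we get $v=v_0(x_n)+b(x_n)\cdot x'$. Taking $|x'|\approx1+x_n$ in the growth bound gives $|b|\le c(1+x_n)^{s+\gamma-1}$. Each component $b_i=v(\cdot+e_i)-v$ is a generalized solution that depends only on $x_n$, and it is $o(x_n^s)$ at infinity. By Step 2 it vanishes. Applying Step 2 to $v=v_0$ completes the proof.
\end{proof}

\section{Boundary H\"older regularity of $u/d^s$}
We first prove a quantitative estimate at a single boundary point.

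\begin{proposition}\label{prop.eps}
Let $0<\gamma<\gamma_*$ and $L\ge1$. There are $\ep_0,c>0$, depending only on $n,s,p,\gamma,L$, with the following property. Let $\Omega$ be $(\gamma,L)$-regular with $0\in\partial\Omega$, and let $u$ be a weak solution to $(-\Delta_p)^su=f$ in $\Omega\cap B_1$. Assume that
\[
|u-d^s|\le\ep_0d^s\ \text{ in }B_1,\qquad|u|\le L|x|^s\ \text{ outside }B_1,
\]
and that $|f-Q(u)|\le L|x|^{(\gamma-s)_+}$ in $\Omega\cap B_1$ for some $Q\in\cP_m$. Then there is a number $a$ with $|a-1|\le\ep_0$ and
\[
|u(x)-a\,d^s(x)|\le c|x|^{s+\gamma}\qquad\text{in }B_1.
\]
\end{proposition}
\begin{proof}
We may assume that $\nu_0=e_n$. Fix a nonzero $\varphi_0\in C_c^\infty(B_{1/4}(e_n/2))$ with $\varphi_0\ge0$. By \eqref{eq.dom}, there is $\rho_0=\rho_0(\gamma,L)\in(0,1)$ such that $d\ge\rho/8$ on the support of $\varphi_0(\cdot/\rho)$ whenever $\rho\le\rho_0$. For such $\rho$, define $a(\rho)$ and $\theta(\rho)$ by
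\[
\int\big(u-a(\rho)d^s\big)\varphi_0(x/\rho)\,dx=0,\qquad\theta(\rho)\coloneqq\rho^{-s-\gamma}\sup_{B_\rho}|u-a(\rho)d^s|.
\]
Then $|a(\rho)-1|\le\ep_0$, and
\begin{equation}\label{eq.a}
|a(\rho')-a(\rho)|\le c\,\theta(\rho)\rho^\gamma\qquad\text{for }\rho/2\le\rho'\le\rho.
\end{equation}
It therefore suffices to prove that $\theta\le c$ on $(0,\rho_0]$.

\textbf{Step 1: The blow-up sequence.} Suppose that this fails. Then there are $\Omega_j,u_j,f_j,Q_j$ satisfying the assumptions with $\ep_0=1/j$, and radii $r_j>0$, such that
\[
j\le\Theta_j\coloneqq\sup_{r_j\le\rho\le\rho_0}\theta_j(\rho)<\infty.
\]
We keep writing $d$ for the distance function of $\Omega_j$. Choose $\rho_j\in[r_j,\rho_0]$ and $x_j\in\Omega_j\cap B_{\rho_j}$ such that, with $a_j\coloneqq a_j(\rho_j)$,
\[
|u_j(x_j)-a_jd^s(x_j)|\ge\tfrac14\Theta_j\rho_j^{s+\gamma}.
\]
Put $d_j\coloneqq d(x_j)\le\rho_j$ and $\ep_j\coloneqq\Theta_j\rho_j^{s+\gamma}d_j^{-s}$. Since $|u_j-a_jd^s|\le2d^s/j$ in $B_1$, we have
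\begin{equation}\label{eq.epsj}
j\rho_j^\gamma\le\ep_j\le8/j.
\end{equation}
In particular, $\rho_j\to0$. Summing \eqref{eq.a} over dyadic radii, and using $|u_j|\le c|x|^s$ for $|x|\ge\rho_0$, we get
\begin{equation}\label{eq.growth}
|u_j-a_jd^s|\le c\,\Theta_j(\rho_j+|x|)^{s+\gamma}\qquad\text{in }\R^n.
\end{equation}

Let $z_j$ be a boundary point nearest to $x_j$. By \eqref{eq.dom}, $x_j=z_j+d_j\nu_{z_j}$. Let $O_j$ be an orthogonal map with $O_je_n=\nu_{z_j}$, and set
\[
T_jy\coloneqq z_j+d_jO_jy,\qquad\tilde u_j\coloneqq\frac{u_j\circ T_j}{a_jd_j^s},\qquad\Delta_j\coloneqq\frac{d\circ T_j}{d_j},\qquad w_j\coloneqq\frac{\tilde u_j-U}{\ep_j}.
\]
Since $\Delta_j(e_n)=1$, we have $|w_j(e_n)|\ge1/8$.

\textbf{Step 2: Verification of condition (A).} From \eqref{eq.dom}, \eqref{eq.epsj} and \eqref{eq.growth} we obtain
\begin{gather}
(y_n-h)_+\le\Delta_j\le(y_n+h)_+\quad\text{in }B_R,\qquad\text{where }h\coloneqq L\ep_jR^{1+\gamma}/j,\label{eq.Delta}\\
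|\tilde u_j-\Delta_j^s|\le c\,\ep_j\big(1+(d_j/\rho_j)|y|\big)^{s+\gamma},\qquad|\tilde u_j|\le c|y|^s.\label{eq.ut}
\end{gather}
Let $1\le R\le\ep_j^{-1/\gamma}$. Then $d_jR\le j^{-1/\gamma}$, so $T_j(B_R)\subset B_1$ for large $j$. Thus $0\le\tilde u_j\le2\Delta_j^s$ in $B_R$. By the mean value theorem and \eqref{eq.ut},
\[
|\tilde u_j^{1/s}-\Delta_j|\le cR^{1-s}\,\ep_jR^{s+\gamma}=c\,\ep_jR^{1+\gamma}\qquad\text{in }B_R.
\]
Together with \eqref{eq.Delta}, this shows that $\tilde u_j$ is $(\ep_j,M)$-flat with $M$ independent of $j$.

By \eqref{eq.Delta}, $(\Delta_j^s-U)/\ep_j\to0$ locally uniformly in $H$. So \eqref{eq.ut} gives the required bound on $\limsup|w_j|$. Finally, on compact subsets of $H$,
\[
(-\Delta_p)^s\tilde u_j=a_j^{1-p}d_j^s\,f_j\circ T_j=\tilde Q_j(\tilde u_j)+O\big(d_j^s\rho_j^{(\gamma-s)_+}\big)
\]
with $\tilde Q_j\in\cP_m$. By \eqref{eq.epsj}, the error is $O(\rho_j^\gamma)=o(\ep_j)$.

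\textbf{Step 3: Conclusion.} Let $v$ be the weak limit given by Proposition \ref{prop.cpt}. We may assume that $d_j/\rho_j$ converges. If the limit is zero, then $v$ is bounded by \eqref{eq.ut}. So $v=0$ by Theorem \ref{thm.liou}.

If the limit is positive, we use that $v=bU$ for some $b\in\R$, again by Theorem \ref{thm.liou}. Along a subsequence, $\varphi_0(T_j\,\cdot/\rho_j)$ converges uniformly to a nonzero function $\varphi_\infty\ge0$. Since $\Delta_j\ge1/8$ on their supports, all these functions are supported in a fixed compact subset of $H$. The definition of $a_j$ then gives $\int v\varphi_\infty\,dy=0$, so $b=0$.

In both cases, Proposition \ref{prop.cpt} yields $w_j(e_n)\to0$. This contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.reg}]
After dividing $u$ by a constant, we may assume that $u/d^s\to1$ at $z_0$. Choose $r_0>0$ such that $d^s/2\le u\le2d^s$ in $B\coloneqq B_{r_0}(z_0)\subset B_2$. Let $u_1$ equal $u$ in $B$ and $0$ elsewhere. In $\Omega\cap B_{r_0/2}(z_0)$ we have
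\[
(-\Delta_p)^su_1(x)=f(x)+\int_{\R^n\setminus B}\big[J(t)-J(t-u(y))\big]K(x-y)\,dy,\qquad t=u(x).
\]
Fix $z\in\partial\Omega\cap B_{r_0/4}(z_0)$. Replacing $K(x-y)$ by $K(z-y)$ produces an error $O(|x-z|)$. Since $J^{(i)}(0)=0$ for $i\le m$,
\[
J(t)-J(t-b)=G_t(0)-G_t(b)-\sum_{i=0}^m\frac{t^i}{i!}J^{(i)}(-b).
\]
By \eqref{eq.G}, $|G_t(0)-G_t(b)|\le ct^\mu(1+|b|)^{p-1}$, and $t^\mu\le c|x-z|^{\gamma'-s}$. Hence there is $Q_z\in\cP_m$ with
\[
|(-\Delta_p)^su_1-Q_z(u_1)|\le c|x-z|^{(\gamma-s)_+}\qquad\text{in }\Omega\cap B_{r_0/2}(z_0),
\]
where $c$ does not depend on $z$.

Consider the functions $\rho^{-s}u_1(z+\rho\,\cdot)$ for small $\rho$. They satisfy the assumptions of Proposition \ref{prop.eps} on the domain, the growth and the right-hand side, with a constant independent of $z$ and $\rho$. They also satisfy the smallness assumption once $\rho$ and $|z-z_0|$ are small. Thus, for all $z\in\partial\Omega$ and all $x$ near $z_0$,
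\begin{equation}\label{eq.exp}
|u(x)-a(z)d^s(x)|\le c|x-z|^{s+\gamma}.
\end{equation}

Let $z,z'$ be two such boundary points. We apply \eqref{eq.exp} for both of them at $x=z+|z-z'|\nu_z$, where $d(x)\ge|z-z'|/2$. This gives $|a(z)-a(z')|\le c|z-z'|^\gamma$. For a general $x\in\Omega$ near $z_0$, we apply \eqref{eq.exp} at a nearest boundary point $z'$ and get $|u(x)/d^s(x)-a(z')|\le c\,d^\gamma(x)$. Since $d(x)\le|x-z|$ and $|z-z'|\le2|x-z|$, estimate \eqref{eq.reg} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For bounded $f$, the quotient $u/d^s$ extends continuously to $\overline\Omega$ \cite{IMS20,IM24}. For nontrivial $f\ge0$, Hopf's lemma gives $\inf_\Omega u/d^s>0$ \cite{DQ17,IMP23}. Thus Theorem \ref{thm.reg} applies at every boundary point, and a finite covering gives the result. The positive first eigenfunction is bounded, and so is at most $cd^s$. Its right-hand side satisfies $\lambda u^{p-1}\le cd^{s(p-1)}$, which gives \eqref{eq.f} with $f_z=0$ when $\gamma<sp$.
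\end{proof}

\section{Sharpness of the exponent}
\subsection{Counterexamples}
\begin{proof}[Proof of Theorem \ref{thm.sharp}]
It suffices to construct, for $n=1$, a solution $u\ge0$ of $(-\Delta_p)^su=0$ in $(0,1)$ with the following properties. It vanishes on $(-\infty,0]$, it satisfies $u\le2U$, the quotient $u/U$ is as close to $1$ on $(0,1)$ as we wish, and
\begin{equation}\label{eq.bad}
\text{there is no $a$ with }u=aU+O(x^{s+\gamma})\text{ as }x\to0^+.
\end{equation}
Indeed, Proposition \ref{prop.eps} with the exponent $\gamma_*/2$ then shows that $u/U$ has a positive limit at $0$. By Fubini's theorem, $u(x_n/2)$ solves \eqref{eq.main} in every dimension. We may decrease $\gamma>\gamma_*$ whenever convenient.

\medskip
\textbf{Case 1: $\gamma_*<\bar\gamma$.} Let $\zeta$ be a zero of $\Phi$ with $\re\zeta=\gamma_*$, and put $V\coloneqq\re x^{s+\zeta}$ for $x>0$. We may assume that $\gamma<\bar\gamma$ and that no zero of $\Phi$ has real part $\gamma$. We fix $\gamma'$ and $m$ as in Section \ref{sec.tail}.

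\textbf{Step 1: Approximate solutions of the linearized equation.} Let $\theta\in C_c^\infty([0,2))$ equal $1$ on $[0,1]$. For $x<1/2$ and $y>1$ we have $k(x,y)=(p-1)y^{-1-2s}\kappa(x/y)$. If $0<\re\beta<s$, then Lemma \ref{lem.Phi}(iv) gives
\[
\cL(\theta x_+^{s+\beta})(x)=c_0\Phi(\beta)x^{\beta-s}+(p-1)\int_1^\infty\kappa(x/y)(1-\theta(y))\,y^{\beta-s-1}\,dy.
\]
We insert \eqref{eq.kappa} in the last integral. The coefficient of each $x^{is}$ is meromorphic in $\beta$, with a single pole at $(i+1)s$. The remainder is holomorphic for $\re\beta<\gamma'$, and it is $O(x^{\gamma'-s})$. Continuing analytically to $\beta=\zeta$, we obtain
\[
\cL(\theta x_+^{s+\zeta})=\sum_{i=0}^mA_ix^{is}+O(x^{\gamma'-s})\qquad\text{for some }A_i\in\mathbb C.
\]
On the other hand, for $\phi\in C_c^\infty((1,2);\mathbb C)$,
\[
\cL\phi=-(p-1)\sum_{i=0}^m\kappa_ix^{is}\int\phi(y)\,y^{-1-(i+2)s}\,dy+O(x^{\gamma'-s}).
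\]
Since $\kappa_i\ne0$, we can choose $\phi$ so that $W\coloneqq\theta x_+^{s+\zeta}+\phi$ satisfies $\cL W=O(x^{\gamma'-s})$ on $(0,1/2)$. For $R>2$ set $V_R\coloneqq\re[R^{s+\zeta}W(\cdot/R)]$. Then $V_R=V$ on $(0,1]$, and
\[
|V_R|\le c\,x_+^{s+\gamma_*},\qquad|V_R|\le c_RU,\qquad|\cL V_R|\le cR^{\gamma_*-\gamma'}\ \text{ on }(0,1].
\]

\textbf{Step 2: Exact solutions.} Let $u$ solve $(-\Delta_p)^su=0$ in $(0,1)$, with $u=\bar u\coloneqq U+\ep V_R$ outside $(0,1)$. By comparison, $|u-U|\le c_R\ep U$. Given $\sigma>0$, we claim that $|u-\bar u|\le\sigma\ep$ if $R$ is large and then $\ep$ is small.

The function $\phi\coloneqq(u-\bar u-\sigma\ep)_+$ is supported in $[x_0,1]$, where $x_0>0$ depends on $R$ and $\sigma$ but not on $\ep$. Near this interval, $\ep^{-1}(-\Delta_p)^s\bar u\to\cL V_R$ uniformly as $\ep\to0$. This follows from Lemma \ref{lem.smooth}, \eqref{eq.I} and \eqref{eq.ktail}. We test the difference of the equations for $u$ and $\bar u$ with $\phi$. By monotonicity, we may discard all pairs of points except those with one point in $(-\infty,0)$. This gives
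\[
\int\phi\,\big(J(u)-J(\bar u)\big)\frac{x^{-sp}}{sp}\,dx\le\ep\big(cR^{\gamma_*-\gamma'}+o(1)\big)\int\phi\,dx.
\]
Both $u$ and $\bar u$ are comparable to $U$, and $u-\bar u>\sigma\ep$ wherever $\phi>0$. So the left-hand side is at least $c^{-1}\sigma\ep\int\phi\,x^{-2s}\,dx\ge c^{-1}\sigma\ep\int\phi\,dx$, with $c=c(s,p)$. Hence $\phi=0$. The lower bound is proved in the same way.

We thus obtain solutions $u_j=U+\ep_jw_j$, with $\ep_j\to0$, such that
\[
\sup_{x>0}|u_j/U-1|\to0,\qquad w_j\to V\ \text{ uniformly on }(0,1],\qquad|w_j|\le cx^{s+\gamma_*}\ \text{ for }x\ge1.
\]

\textbf{Step 3: The mode $V$ persists.} Suppose that \eqref{eq.bad} fails for infinitely many $u_j$. For these $j$, there are $a_j\to1$ with
\[
\Theta_j\coloneqq\sup_{x>0}x^{-s-\gamma}|u_j-a_jU|<\infty.
\]
Evaluating at any $\tau\in(0,1)$ gives $|a_j-1|\le\Theta_j\tau^\gamma+c_\tau\ep_j$. If $\Theta_j\le c\ep_j$ along a subsequence, then in the limit $V=bU+O(x^{s+\gamma})$ for some $b$. This is false, because $0<\gamma_*<\gamma$. Therefore $\ep_j=o(\Theta_j)$, and consequently $|a_j-1|=o(\Theta_j)$. It follows that the supremum restricted to $x\ge\tau$ is $o(\Theta_j)$ for each $\tau>0$.

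Hence there are points $x_j\to0$ at which the quotient defining $\Theta_j$ exceeds $\Theta_j/2$. Set
\[
\tilde\ep_j\coloneqq\frac{\Theta_jx_j^\gamma}{a_j},\qquad\tilde u_j(y)\coloneqq\frac{u_j(x_jy)}{a_jx_j^s}=U(y)+\tilde\ep_j\tilde w_j(y).
\]
Then $\tilde\ep_j\le2|u_j(x_j)/U(x_j)-a_j|/a_j\to0$. Moreover, $|\tilde w_j|\le y_+^{s+\gamma}$, $|\tilde w_j(1)|\ge1/2$ and $0\le\tilde u_j\le2U$. As in Step 2 of Proposition \ref{prop.eps}, condition (A) holds.

The weak limit has the form \eqref{eq.liou}, in which every $\zeta$ has real part less than $\gamma$. It is also $O(y^{s+\gamma})$ as $y\to0$, so it vanishes. Proposition \ref{prop.cpt} then gives $\tilde w_j(1)\to0$, a contradiction. Thus $u_j$ satisfies \eqref{eq.bad} for all large $j$.

\medskip
\textbf{Case 2: $\gamma_*=\bar\gamma$.} Since $\gamma_*<1$, we have $\gamma_*=sp$, and $p$ is not an even integer. Let $I\subset(2,3)$ be an interval. Let $g$ equal $0$ on $I$ and $U$ elsewhere, and let $u$ be the solution in $(0,1)$ with exterior datum $g$. Then $u\le U$.

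Given $\sigma\in(0,1/2)$, let $\underline u$ equal $(1-\sigma)U$ on $(-\infty,2)$ and $g$ on $[2,\infty)$. In $(0,1)$,
\[
(-\Delta_p)^s\underline u(x)=\int_2^\infty\big[J(\underline u(x)-g(y))-J(\underline u(x)-(1-\sigma)U(y))\big]K\,dy\le c|I|-c^{-1}\sigma.
\]
Taking $|I|$ small, we get $u\ge(1-\sigma)U$ outside $I$.

In this case we let $m$ be the largest integer less than $p-1$, and we define $G_t$ with this $m$. Lemma \ref{lem.lim} holds for any fixed $m$. We have $G_t(0)=t^{p-1}$. For $t\approx1$ and $b\ge2t$,
\begin{equation}\label{eq.Gfar}
|G_t(b)|+b|G_t'(b)|\le cb^{p-2-m}\ \text{ if $p\notin\mathbb N$},\qquad G_t(b)=-t^{p-1}\ \text{ if $p$ is odd}.
\end{equation}
If $p\notin\mathbb N$, then $m+2>p$, and we may assume that $\gamma<s(m+2)$.

Suppose that \eqref{eq.bad} fails. Then $|u-aU|\le cx_+^{s+\gamma}$ on $\R$ for some $a\in[1/2,1]$. For small $r$ set
\[
u_r(y)\coloneqq\frac{u(ry)}{ar^s},\qquad\ep\coloneqq r^{sp},\qquad w_r\coloneqq\frac{u_r-U}{\ep}.
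\]
Then $|w_r|\le cr^{\gamma-sp}y_+^{s+\gamma}$, which tends to $0$ locally uniformly. Take $D=(1,2)$ and a fixed large $R$. We expand the tail in \eqref{eq.LR} as in the proof of Lemma \ref{lem.tail}(i), with $t=u_r(x)$.

The term with $J_\ep(\delta U,w_r(x))$ tends to $0$. Replacing $K(x-y)$ by $K(y)$ costs at most $cr^{\gamma-sp}\int_R^\infty y^{\gamma-s-2}\,dy$, which also tends to $0$. So, up to a polynomial in $t$ of degree at most $m$ and a term $o(1)$, the tail equals
\[
\frac1\ep\int_R^\infty\big[G_t(u_r)-G_t(U)\big]K(y)\,dy.
\]
Outside $I/r$, both $u_r$ and $U$ exceed $2t$ and they are comparable. By \eqref{eq.Gfar}, this part of the integral vanishes for odd $p$. For $p\notin\mathbb N$, it is at most $cr^{\gamma-sp}\int_R^\infty y^{\gamma-s(m+2)-1}\,dy$, which tends to $0$.

On $I/r$ we have $u_r=0$, and $\int_{I/r}K(y)\,dy=\ep\int_IK(y)\,dy$. By \eqref{eq.Gfar}, this part converges uniformly on $D$ to $c_1U^{p-1}$. Here $c_1=\int_IK$ if $p\notin\mathbb N$, and $c_1=2\int_IK$ if $p$ is odd. Lemma \ref{lem.lim}(i) with $v=0$ now gives $P(U)=c_1U^{p-1}$ on $D$ for some polynomial $P$ of degree less than $p-1$. This is impossible, so \eqref{eq.bad} holds.
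\end{proof}

\subsection{The value of the exponent}
\begin{proof}[Proof of Theorem \ref{thm.val}]
We write $\Phi_p$ when the dependence on $p$ matters.

\textbf{Step 1: The case $p=2$ and its neighborhood.} We evaluate \eqref{eq.Phi} by Beta integrals, continued analytically in $s$. The reflection formula then gives
\[
\Phi_2(\zeta)=-\frac{\Gamma(s-\zeta)\Gamma(1+s+\zeta)\sin\pi\zeta}{\Gamma(1+2s)\sin\pi s}.
\]
This proves (i), and it shows that $\Phi_2(1)=0$.

The function $(\zeta-s)\Phi_p(\zeta)/\zeta$ is holomorphic in $-1<\re\zeta<\min\{2s,1\}$. It depends continuously on $p$, and it has no zeros there when $p=2$. With Lemma \ref{lem.Phi}(iii), this gives $\liminf_{p\to2}\gamma_*\ge\min\{2s,1\}$. Since $\gamma_*\le\min\{1,sp\}$ for $p\ne2$ near $2$, we obtain (iii).

\textbf{Step 2: The case $1<p<2$.} We use the interlacing argument familiar from meromorphic L\'evy processes \cite{KKP12}. The binomial series of both factors of $\kappa$ have positive coefficients. Hence $\kappa(t)t^{s-1}=\sum_\lambda a_\lambda t^{\lambda-1}$ with $a_\lambda>0$, where $\lambda$ runs over $\{(i+1)s+l:\ i,l\in\mathbb N_0\}$. For $-1<\zeta<0$ we may integrate term by term. With $X=\zeta(\zeta+1)$, we get
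\[
\Phi(\zeta)=-X\sum_\lambda\frac{a_\lambda(2\lambda+1)}{\lambda(\lambda+1)}\cdot\frac1{\lambda(\lambda+1)-X}.
\]
The identity extends by analytic continuation. If $\re\zeta>0$ and $\zeta$ is not real, then $X$ is not real, and the sum has nonzero imaginary part. So all zeros with positive real part are real.

The two smallest values of $\lambda$ are $s$ and $2s$. The sum is positive for $0<\zeta<s$, and it increases from $-\infty$ to $+\infty$ on $(s,2s)$. Thus $\Phi$ has exactly one zero $\gamma_1$ with $0<\re\gamma_1<2s$. It lies in $(s,2s)$, and $\Phi>0$ on $(s,\gamma_1]\setminus\{\gamma_1\}$.

It remains to show that $\gamma_1<1$ when $s>1/2$. For $0<\re\zeta<2s$ we have the convergent representation
\[
\Phi_p(\zeta)-\Phi_2(\zeta)=\int_0^1\Big[\Big(\frac{1-t^s}{(1-t)^s}\Big)^{p-2}-1\Big]\frac{t^{s-1}(1-t^{-\zeta})(1-t^{1+\zeta})}{(1-t)^{1+2s}}\,dt.
\]
The bracket is positive, because $1-t^s<(1-t)^s$ and $p<2$. Hence $\Phi_p(1)<\Phi_2(1)=0$, and (ii) follows.

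\textbf{Step 3: Large $p$.} Put $\ell\coloneqq\log p$, and consider $|\re g|\le1/\ell$. The substitution $w=t^s$ gives
\[
s\Phi(sg)=\int_0^1\beta(w)^{p-2}\,\frac{(1-w^{-g})(1-w^{1/s+g})}{(1-w^{1/s})^{1+2s}}\,dw,\qquad\beta(w)\coloneqq\frac{1-w}{(1-w^{1/s})^s}.
\]
We have $\beta(w)=1-w+O(w^{1/s})$ near $0$, and $\beta<1$ on $(0,1]$. So $\beta(w)\le e^{-w/c}$ on $[0,1]$.

The integral over $(1/2,1)$ is $O(e^{-p/c}(1+|g|^2))$. By \eqref{eq.re}, its real part is at least $-ce^{-p/c}$. On $(0,1/2)$ we substitute $w=y/p$. For $y\le\ell^2$, the weight $\beta^{p-2}(1-w^{1/s})^{-1-2s}$ equals $e^{-y}(1+O(p^{-\alpha}))$ for some $\alpha=\alpha(s)>0$. For larger $y$, it is at most $ce^{-y/c}$. Altogether,
\begin{equation}\label{eq.asym}
sp\,\Phi(sg)=1-p^g\Gamma(1-g)+E(g),\qquad|E(g)|\le cp^{-\alpha}(1+|g|^2),\qquad\re E(g)\ge-cp^{-\alpha}.
\end{equation}

Near the origin, $p^g\Gamma(1-g)=e^{\Xi(g)}$ with
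\[
\Xi(g)=(\ell+\gamma_E)g+\frac{\pi^2}{12}g^2+O(|g|^3),
\]
where $\gamma_E$ is Euler's constant. For each fixed integer $l$ and large $p$, the equation $\Xi(g)=2\pi il$ has a unique small solution $g_l$. Taking imaginary and real parts, we find
\[
\im g_l=(1+o(1))\frac{2\pi l}{\ell},\qquad\re g_l=(1+o(1))\frac{\pi^4l^2}{3\ell^3}.
\]
By \eqref{eq.asym} and Rouch\'e's theorem, $g\mapsto\Phi(sg)$ has exactly one zero in the disc $\{|g-g_l|<\ell^{-4}\}$. For $l=0$, this zero is $0$.

Conversely, suppose that $\Phi(sg)=0$ and $0<\re g\le40\ell^{-3}$. Taking real parts in \eqref{eq.asym} gives $|\Gamma(1-g)|\ge1-c\ell^{-2}$. The product formula implies $|\Gamma(x+iy)|\le\Gamma(x)(1+y^2/x^2)^{-1/2}$ for $x>0$, so $|g|\le c/\ell$. Then \eqref{eq.asym} shows that $\Xi(g)=2\pi il+O(p^{-\alpha})$ for some bounded integer $l$. Hence $g$ lies in one of the discs above, with $l\ne0$. The smallest real part is obtained for $l=\pm1$, and this proves (iv).
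\end{proof}

\end{document}
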